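\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\TP}{{\mathcal T}{\mathcal P}}
\newcommand{\Gr}{\mbox{\it Grass}}
\newcommand{\chiR}{\chi_{\R}}
\newcommand{\Oo}{\Omega^\circ}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Real Schubert calculus in every dimension]{Real Schubert calculus in
every dimension: Euler characteristic and signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an intersection of Schubert cells in a Grassmannian, of any
dimension, given by flags that osculate a rational normal curve at real points,
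or by any totally positive sequence of flags.
We prove that the Euler characteristic of its real points equals the signature
of the corresponding general complex intersection.
In dimension zero this is the reality statement conjectured by Shapiro and
Shapiro.
The formula also holds on flag manifolds, for conditions with separated
descents.
Shapiro and Shapiro had originally proposed a different relation, the
$M$-property.
We show that it holds on a Grassmannian exactly when that Grassmannian is a
projective space or $\Gr(2,4)$.
\end{abstract}

\maketitle

\section{Introduction}

The conjecture of Shapiro and Shapiro is best known as a statement about finite
sets: a Schubert problem on a Grassmannian has only real solutions when its
flags osculate a rational normal curve at real points.
Its authors posed it in every dimension.
They predicted that an intersection of Schubert cells for such flags has the
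{\it $M$-property}, meaning that its real points and its complex points have
the same sum of $\Z/2$-Betti numbers.

Sottile~\cite{So} studied the case of dimension zero.
He proved that reality for hypersurface conditions implies reality for Pieri
Schubert data, both for osculating flags~\cite[Theorem 3.3]{So} and for totally
positive sequences of flags~\cite[Theorem 4.2]{So}.
He also gave a counterexample on a two-step flag manifold.
The zero-dimensional conjecture for Grassmannians was proved by Eremenko and
Gabrielov for $2$-planes~\cite{EG}, and by Mukhin, Tarasov, and Varchenko in
general~\cite{MTV1,MTV2}.
Levinson and Purbhoo gave a topological proof~\cite{LP}, and Karp and Purbhoo
extended the theorem to hypersurface conditions given by secant
flags~\cite{KP}.
In dimension one, Levinson~\cite{Le} described the real points and found that
these curves need not have the maximal number of real components.

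We give a relation between the real and the complex points which holds in every
dimension.
For a variety $X$ defined over $\R$, let $\chiR(X)$ be the Euler characteristic
with compact supports of $X(\R)$.
The {\it signature} of $X$ is
$$
 \sigma(X)\ :=\ \sum_{i,a,b}(-1)^{i+a}\,h^{a,b}\bigl(H^i_c(X(\C))\bigr).
$$
This is additive under cutting $X$ into subvarieties.
When $X$ is smooth and projective it is the signature of the manifold $X(\C)$,
by the Hodge index theorem.
For a finite set, $\chiR=\sigma$ says that every point is real.

Let $\Gr(p,m+p)$ be the Grassmannian of $p$-planes in $\C^{m+p}$.
Positive sequences of real flags are defined in Section~\ref{sec:pos}.
They include flags osculating a real rational normal curve at increasing real
points, and the increasing sequences of~\cite[Section 4]{So}.

\begin{thm}\label{thm:grass}
Let $F^1,\dots,F^r$ be a positive sequence of real flags.
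Let $X\subset\Gr(p,m+p)$ be an intersection of Schubert cells, or of Schubert
varieties, one for each flag.
Let $X^{\rm gen}$ be the intersection given by the same conditions and general
flags.
Then
$$
 \chiR(X)\ =\ \sigma(X^{\rm gen}).
$$
\end{thm}

There is no restriction on the conditions or on the dimension of $X$.
Positive sequences form an open set, so for almost all of them the theorem
reads $\chiR(X)=\sigma(X)$.
The right side is computed in the cohomology ring of the Grassmannian by
formula~(\ref{eq:generic}) below.
For a zero-dimensional problem it is the number of complex solutions.
Osculating Schubert varieties meet properly~\cite{EH}, so we recover the theorem
of Mukhin, Tarasov, and Varchenko, which our proof does not use.

Here is the simplest case in dimension two.

\begin{ex}
Let $m,p>1$, and let $X$ be the surface of $p$-planes meeting $mp-2$ osculating
$m$-planes nontrivially.
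With $d_{m,p}$ the degree of the Grassmannian,
$$
 \chi(X(\R))\ =\ \frac{d_{m,p}}{3}
   \left(\frac{(m-p)^2}{mp-1}-mp+4\right).
$$
Indeed, $X^{\rm gen}$ is smooth, so $3\sigma$ is its first Pontryagin number.
In terms of Schubert classes, its Pontryagin class is the restriction of
$(m-p)(S_2-S_{11})-(mp-4)S_1^2$.
Frobenius's formula for the character of a transposition gives
$\int(S_2-S_{11})S_1^{mp-2}=d_{m,p}(m-p)/(mp-1)$.
The values are $-3$ for the quintic del Pezzo surface in $\Gr(2,5)$, $-16$ for
the section of $\Gr(2,6)$, and $-70$ for that of $\Gr(3,6)$.
\end{ex}

We also settle the original conjecture for Grassmannians.

\begin{thm}\label{thm:M}
Every intersection of Schubert cells in $\Gr(p,m+p)$, given by flags osculating
a real rational normal curve at distinct real points, has the $M$-property if
and only if $\min(m,p)=1$ or $m=p=2$.
\end{thm}

The equality $\chiR=\sigma$ was discovered for primitive patchworking in toric
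varieties by Itenberg~\cite{It}, and was extended by Bertrand and
Bihan~\cite{BB}.
Brugall\'e~\cite{Br} explained it through semistable degenerations.
Those results concern varieties near a tropical limit, and they suggested the
form of Theorem~\ref{thm:grass}.
Degeneration is also the method of~\cite{EH,So,Va} for counting solutions to
Schubert problems.
We follow the Euler characteristic through a sequence of degenerations by a
torus, without constructing a semistable model.
\medskip

In Section~\ref{sec:pos} we state the theorem for flag manifolds and show that
the real topology does not depend on the choice of positive flags.
Section~\ref{sec:degen} describes the effect of one degeneration on $\chiR$ and
on $\sigma$.
Section~\ref{sec:proof} proves the theorem, first for Grassmannian conditions
and then in general.
In Section~\ref{sec:further} we prove Theorem~\ref{thm:M} and list some
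questions.

\section{Total positivity}\label{sec:pos}

\subsection{Positive sequences of flags}
We work in $\C^n$.
A real $n\times N$-matrix with $N\geq n$ is {\it positive} if its maximal minors
are non-zero and have the same sign.
It is {\it totally positive} if its minors of every size are positive.
We use two facts from~\cite{Po}.
\begin{enumerate}
\item[(P1)] The positive matrices, modulo $GL_n(\R)$, form a connected set.
\item[(P2)] A matrix whose maximal minors have weakly the same sign is positive
 if its minors on cyclically consecutive columns are non-zero.
\end{enumerate}
The second holds because the Grassmann necklace determines the cell of the
nonnegative Grassmannian.

Real flags $F^1,\dots,F^r$ form a {\it positive sequence} if there is a positive
matrix $Z=[Z_1|\cdots|Z_r]$ with square blocks such that $F^j_a$ is spanned by
the first $a$ columns of $Z_j$, for all $j$ and $a$.

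Let $\TP$ be the semigroup of upper unitriangular matrices in which every minor
that can be non-zero is positive.

\begin{lem}\label{lem:tp}
Let $M_1,\dots,M_r$ be invertible real matrices with $M_{j+1}=g_jM_j$ and
$g_j\in\TP$.
The flags spanned by their initial rows form a positive sequence.
\end{lem}

This is the order on flags in~\cite[Section 4]{So}.
As noted there, flags osculating the rational normal curve at
$s_1<\dots<s_r$ have this form.
\medskip

\noindent{\bf Proof. }
Any $g\in\TP$ acts on the rows $e_1,\dots,e_n$ of a matrix in $n-1$
rounds~\cite{BFZ}.
Round $l$ replaces $e_i$ by $e_i+t_{l,i}e_{i+1}$ for $i=1,\dots,n-l$ in turn,
where $t_{l,i}>0$.
Let $e_i^{(l)}$ be row $i$ after $l$ rounds, and record $z_{l+1}:=e_1^{(l)}$ for
$l=0,\dots,n-1$.
Induction on $i$ gives $e_i^{(l)}\in\langle z_{l+1},\dots,z_{l+i}\rangle$ when
$l+i\leq n$.
So the first $a$ recorded vectors span the first $a$ old rows, and the last $a$
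span the first $a$ new rows.

Factor $g_j=g_j''g_j'$ in $\TP$ for $j<r$, and choose any $g'_r\in\TP$.
Starting from $M_1$, apply $g_1',g_1'',g_2',\dots,g_r'$, and let $Z_j$ consist
of the vectors recorded while applying $g_j'$.
Consider the list of all vectors recorded so far, followed by the current rows.
Each step repeats a vector of this list, or adds to a vector a positive multiple
of the next one.
Hence the maximal minors of $Z$ have weakly the same sign.
A cyclically consecutive minor is, up to a non-zero factor, the determinant of
the first $n-a$ rows of an invertible matrix $M$ and the first $a$ rows of $gM$,
for some $g\in\TP$.
This is non-zero, as the upper right corner minors of $g$ are positive.
Now apply (P2).
\qed

\subsection{Schubert data on a flag manifold}
For $D\subset\{1,\dots,n-1\}$, let $\F(D)$ be the manifold of flags
$V=(V_d)_{d\in D}$ with $\dim V_d=d$, and put $V_n=\C^n$.
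The {\it cells} $\Oo_wF$ of a complete flag $F$ are the orbits on $\F(D)$ of the
stabilizer of $F$.
For real $F$, their real points form a Whitney stratification, as they are the
finitely many orbits of a real algebraic group.

Let $D_1,\dots,D_r$ be non-empty sets with
$$
 \max D_j\ \leq\ \min D_{j+1}\qquad\mbox{for }j=1,\dots,r-1.
$$
Let $D$ be their union and $\pi_j:\F(D)\to\F(D_j)$ the projections.
A choice of a cell type $w_j$ on each $\F(D_j)$ is {\it separated Schubert
data}.
Given flags $F^1,\dots,F^r$, it defines
\begin{equation}\label{eq:X}
 X\ :=\ \bigcap_{j=1}^r\pi_j^{-1}\bigl(\Oo_{w_j}F^j\bigr)\ \subset\ \F(D).
\end{equation}
When each $D_j$ has one element, we call the data {\it Grassmannian}.
This is the order of conditions in the monotone conjecture of~\cite{RSSS}, and
the general notion is that of separated descents~\cite{KZ3}.

\begin{thm}\label{thm:main}
For separated Schubert data and any positive sequence of flags,
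$\chiR(X)=\sigma(X^{\rm gen})$.
\end{thm}

Theorem~\ref{thm:grass} is the case $D_1=\dots=D_r=\{p\}$, since Schubert
varieties are unions of cells.
The hypothesis on the order cannot be dropped: in~\cite[Counterexample 5.1]{So}
we have $\chiR=2$ and $\sigma=4$.

The first step is to show that we may choose the flags.

\begin{prop}\label{prop:isotopy}
For separated Schubert data and a positive sequence of flags, the
intersection~{\rm(\ref{eq:X})} is transverse at each real point.
The homeomorphism type of $X(\R)$ does not depend on the flags.
\end{prop}

Levinson proved smoothness of the real points for osculating Schubert
curves~\cite{Le}.
Our proof bends the polygon $Z$.
It uses (P2) as a discrete form of the fact that a closed convex curve remains
convex when deformed through locally convex curves~\cite{Sh}.
(An apparent counterexample to reality for convex curves was withdrawn
in~\cite{SS}.)
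\medskip

\noindent{\bf Proof. }
The trace form identifies the cotangent space of $\F(D)$ at $V$ with the
matrices that map each subspace of $0\subset V\subset\C^n$ into the preceding
one.
Let $V\in X(\R)$, and suppose that $\xi_1+\dots+\xi_r=0$, where $\xi_j$ is a
real conormal vector to the $j$th condition.
We must show that every $\xi_j$ is zero, and we may assume $r\geq2$.

As $\xi_j$ is conormal to an orbit of the stabilizer of $F^j$, we have
$\xi_jF^j_a\subset F^j_{a-1}$.
As it is pulled back from $\F(D_j)$, it kills $V_{\min D_j}$ and has image in
$V_{\max D_j}$.
Thus $\xi_j\xi_i=0$ for $i<j$, and so
$(1+t\xi_r)\cdots(1+t\xi_1)=1$ for all $t\in\R$.
Set
$$
 g_j:=(1+t\xi_1)^{-1}\cdots(1+t\xi_j)^{-1},\qquad
 Z(t):=[\,g_1Z_1\,|\cdots|\,g_rZ_r\,].
$$
Then $\det g_j=1$ and $g_r=g_0=1$.
The matrix $g_{j-1}^{-1}g_j$ fixes the exterior product of the first $a$ columns
of $Z_j$, for each $a$.
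Hence the cyclically consecutive minors of $Z(t)$ do not depend on $t$.
By (P2), the set of $t$ for which $Z(t)$ is positive is closed as well as open.
So $Z(t)$ is positive for every real $t$.

Let $z$ be a column of $Z_{j-1}$, where $Z_0:=Z_r$, and let $Z'$ consist of
$n-1$ columns of $Z_j$.
Up to sign, the corresponding minor of $Z(t)$ is
$$
 \det[\,g_{j-1}z\,|\,g_jZ'\,]\ =\ \det[\,z\,|\,Z'\,]+t\det[\,\xi_jz\,|\,Z'\,].
$$
It has no real zero, so $\det[\,\xi_jz\,|\,Z'\,]=0$.
This holds for all $z$ and $Z'$, and therefore $\xi_j=0$.

Now let $w_1,\dots,w_r$ and $Z$ vary.
The sets $X(\R)$ form a Whitney stratification of the product of $\F(D)(\R)$
with the space of positive matrices, and each stratum maps submersively to that
space.
Thom's first isotopy lemma~\cite[Part I, \S1.5]{GM} and (P1) finish the proof.
\qed

\section{Degeneration by a torus}\label{sec:degen}

\subsection{The signature of an intersection}
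Let $Y$ be a flag manifold.
From now on varieties and morphisms are defined over $\R$.
A {\it map} is a morphism $f:A\to Y$ with $A$ smooth and projective.
Transversality of maps is required at all complex points.
A variety over $Y$ is a {\it signed sum} of maps if this holds in the
Grothendieck group of real varieties over $Y$, whose relations are
$[X]=[X']+[X\setminus X']$ for $X'$ closed in $X$.
Such identities are preserved by fibre products.

Let $L$ be the Hirzebruch $L$-class.
By~\cite{BSY}, taken at $y=1$, there is an additive assignment
$X\mapsto\ell(X)\in H^*(Y,\Q)$ on varieties over $Y$ such that
$$
 \ell(f)=\frac{f_*L(A)}{L(Y)}\ \mbox{ for a map }f,
 \qquad\mbox{and}\qquad \sigma(X)=\int_YL(Y)\,\ell(X).
$$
Write $\langle a,b\rangle:=\int_YL(Y)ab$, a nondegenerate pairing.
If maps $f:A\to Y$ and $g:B\to Y$ are transverse, then the tangent bundle of
$A\times_YB$ is stably $TA+TB-TY$.
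Thus
\begin{equation}\label{eq:product}
 \ell(A\times_YB)=\ell(f)\ell(g),\qquad
 \sigma(A\times_YB)=\langle\ell(f),\ell(g)\rangle.
\end{equation}
Similarly, base change along a projection $\pi$ of flag manifolds replaces
$\ell(f)$ by $\pi^*\ell(f)$.

Each cell $\Oo_wF$ is the complement of a divisor with simple normal crossings
in a Bott--Samelson variety~\cite[\S2.2]{Bri}.
By inclusion and exclusion, the cell is a signed sum of maps that are
equivariant for the stabilizer of $F$.
We call these its {\it Bott--Samelson maps}.
At each point, the image of the differential of such a map contains the tangent
space to a cell of $F$.
So they inherit every transversality property that the cells of $F$ have.

The class $\ell_w:=\ell(\Oo_wF)$ is the Schubert class plus terms of higher
degree.
Hence the $\ell_w$ form a basis of $H^*(Y,\Q)$.
By~(\ref{eq:product}),
\begin{equation}\label{eq:cell}
 \sigma(f^{-1}\Oo_wF)\ =\ \langle\ell(f),\ell_w\rangle
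\end{equation}
whenever $f$ is transverse to the cells of $F$.

Flags $F^1,\dots,F^r$ are {\it general} if the intersections~(\ref{eq:X}) are
transverse for all $w_1,\dots,w_r$.
This holds on a dense Zariski open set~\cite{Kl}, and then
\begin{equation}\label{eq:generic}
 \ell(X^{\rm gen})=\prod_{j=1}^r\pi_j^*\ell_{w_j},\qquad
 \sigma(X^{\rm gen})=\int_{\F(D)}L(\F(D))\prod_{j=1}^r\pi_j^*\ell_{w_j}.
\end{equation}
For the corresponding formula for complex Euler characteristics, and puzzle
rules for such classes, see~\cite{KZ2}.

\subsection{The real Euler characteristic in the limit}
Fix a real basis $e_1,\dots,e_n$.
Let $E^+$ and $E^-$ be the flags with $E^+_a=\langle e_1,\dots,e_a\rangle$ and
$E^-_a=\langle e_{n-a+1},\dots,e_n\rangle$.
For $t>0$, define $\tau_t$ by $\tau_te_i=t^{n-i}e_i$.
Given maps $f:A\to Y$ and $g:B\to Y$, write $A\times_tB$ for the fibre product
of $\tau_tf$ and $g$.

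\begin{lem}\label{lem:limit}
Let $f$ be transverse to the cells of $E^-$.
There are integers $c_w$, depending only on $f$, with the following property.
If $g$ is transverse to the cells of $E^+$, then for all large $t$ the maps
$\tau_tf$ and $g$ are transverse, and
$$
 \chiR(A\times_tB)\ =\ \sum_wc_w\,\chiR(g^{-1}\Oo_wE^+).
$$
\end{lem}

\noindent{\bf Proof. }
{\it Transversality.}
Let $\N(f)$ be the set of matrices which, for some $a\in A$, are cotangent
vectors at $f(a)$ that annihilate the image of $d_af$.
It is a closed cone, since $A$ is compact.
The cells of $E^-$ are the orbits of the lower unitriangular group.
So $f$ is transverse to them exactly when $\N(f)$ contains no non-zero lower
triangular matrix.
Likewise, $\N(g)$ contains no non-zero upper triangular matrix.

We have $\N(\tau_tf)=\tau_t\N(f)\tau_t^{-1}$, and this conjugation multiplies
the $(i,j)$ entry by $t^{j-i}$.
Every unit vector of $\N(f)$ has an entry above the diagonal which is bounded
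away from zero.
Therefore the unit vectors of $\N(\tau_tf)$ approach the upper triangular
matrices uniformly as $t\to\infty$.
For large $t$ the cones $\N(\tau_tf)$ and $\N(g)$ meet only in $0$, so $\tau_tf$
and $g$ are transverse.
The same argument applies on real points, uniformly, to any compact family of
$C^\infty$ functions from compact manifolds to $Y(\R)$ that are transverse to
the cells of $E^+$.
\smallskip

{\it The integers $c_w$.}
Let $C$ be the set of real points of $\Oo_wE^+$.
Call a $C^\infty$ germ $\varphi:(\R^k,0)\to Y(\R)$ {\it admissible} if
$\varphi(0)\in C$ and $\varphi$ is transverse to $C$ at $0$.
Let $\varphi_u$, for $u\in[0,1]$, be a smooth family of admissible germs.
We claim that for all small $\rho>0$ and all $u$, the restrictions of
$\varphi_u$ to the ball $|x|\leq\rho$ and to the sphere $|x|=\rho$ are
transverse to all cells of $E^+$.

Consider sequences $x_i\to0$ and $u_i\to u$, with unit covectors $\zeta_i$
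conormal to the cell through $y_i:=\varphi_{u_i}(x_i)$.
By Whitney's condition (a), every limit of the $\zeta_i$ is conormal to $C$.
So $|\varphi_{u_i}^*\zeta_i|\geq c>0$ for large $i$, which proves the claim for
balls.
If the claim failed for spheres, we could take $\varphi_{u_i}^*\zeta_i$ to
vanish on the hyperplane orthogonal to $x_i\neq0$.
In a chart, Taylor's formula would then give
$$
 \bigl|\zeta_i\bigl(y_i-\varphi_{u_i}(0)\bigr)\bigr|\ \geq\ c|x_i|-O(|x_i|^2).
$$
But the left side is $o(|x_i|)$, by Whitney's condition (b).
This proves the claim.

For an admissible germ, set
$$
 M(\varphi,\rho,t)\ :=\
 \{(a,x)\in A(\R)\times\R^k\mid |x|\leq\rho,\ \tau_tf(a)=\varphi(x)\},
$$
where $\rho$ is small and $t$ is large in terms of $\rho$.
By the claim and the first part of the proof, this is a compact manifold with
boundary.
By Ehresmann's theorem, its diffeomorphism type is independent of $\rho$ and
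$t$ and is constant in smooth families of admissible germs.
The inclusions for different radii are homotopy equivalences.

Composing $\varphi$ with a projection $\R^{k+k'}\to\R^k$ does not change the
homotopy type of $M$.
After such compositions, any two admissible germs $\varphi,\varphi'$ are joined
by a family.
Indeed, the real upper unitriangular group is connected and transitive on $C$,
so we may assume $\varphi(0)=\varphi'(0)$.
In a chart centered at that point, take
$(x,x')\mapsto(1-u)\varphi(x)+u\varphi'(x')$.
Thus $c_w:=\chi(M(\varphi,\rho,t))$ depends only on $f$ and $w$.
\smallskip

{\it The formula.}
Let $\Gamma$ be the semialgebraic set of
$(a,b,u)\in A(\R)\times B(\R)\times(0,1]$ with $\tau_{1/u}f(a)=g(b)$.
Let $q:\Gamma\to B(\R)\times[0,1]$ be the projection, and let $K$ be the
restriction of $Rq_*\Q$ to $B(\R)\times\{0\}$.
This is a constructible complex.
The set $\Gamma$ is a fibre bundle over small $u$, and $B(\R)$ is compact.
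So the cohomology of $K$ is that of $(A\times_tB)(\R)$ for large $t$.
In the same way, its stalk at $b$ is the cohomology of $M(\varphi,\rho,t)$,
where $\varphi$ is the germ of $g$ at $b$.
This stalk has Euler characteristic $c_w$ when $g(b)\in\Oo_wE^+$.
On a compact space, the Euler characteristic of a constructible complex is the
integral of those of its stalks with respect to
$\chi_c$~\cite[\S9.7]{KS}.
That is the formula.
\qed

\subsection{Balanced maps}
Put $\delta:=\chiR-\sigma$.
This is additive and vanishes on a real point.
It also vanishes on Zariski locally trivial $\PP^1$-bundles, and
$\delta(X\times\A^1)=-\delta(X)$.

\begin{lem}\label{lem:vector}
Let $E,E'$ be real flags, $z$ a non-zero real vector, and $d\in D\cup\{n\}$.
Then $\delta$ vanishes on
$\{V\in\Oo_wE\cap\Oo_vE'\mid z\in V_d\}\subset\F(D)$.
\end{lem}

The proof adapts Deodhar's recursion~\cite{De}.
It uses the finiteness of orbits on two flags and a line~\cite{MWZ}.
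\medskip

\noindent{\bf Proof. }
Let $H\subset GL_n$ be the stabilizer of $E'$ and of the line through $z$.
Any two flags are coordinate flags for a common basis, and rescaling that basis
makes each coordinate of a given vector $0$ or $1$.
So $H$ has finitely many orbits on the complete flag manifold, and each is
defined over $\R$.
Every cell in $\F(D)$ is the isomorphic image of a cell of complete flags.
It therefore suffices to show that $\delta(O\cap C)=0$ for each $H$-orbit $O$
and each cell $C$ of $E$ in the complete flag manifold.

We use induction on $\dim C$, the case of a point being clear.
If $\dim C>0$, there are a $\PP^1$-bundle $\pi$, forgetting one subspace, and a
cell $C'$ of smaller dimension, such that $\pi$ is an isomorphism on $C'$ and
$C\sqcup C'=\pi^{-1}\pi(C')$.
Let $\widetilde O:=\pi^{-1}\pi(O)$, a union of orbits.
As $\widetilde O\cap(C\sqcup C')$ is a $\PP^1$-bundle,
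$\delta(\widetilde O\cap C)=-\delta(\widetilde O\cap C')=0$.

The stabilizer in $H$ of a point of $\pi(O)$ is the group of units of a matrix
algebra, so it is connected.
It has finitely many orbits on the fibre $\PP^1$, and so all but one of them are
fixed points.
Hence all orbits in $\widetilde O$ but one map isomorphically to $\pi(O)$.
If $O$ is one of these, then $O\cap(C\sqcup C')\simeq\widetilde O\cap C'$, and
$$
 \delta(O\cap C)\ =\ \delta(\widetilde O\cap C')-\delta(O\cap C')\ =\ 0.
$$
The remaining orbit follows by subtraction from $\widetilde O$.
\qed

\begin{defn}
A map $f$ is {\it balanced} if it is transverse to the cells of $E^-$ and
$\delta(f^{-1}\Oo_vE^-)=0$ for every $v$.
\end{defn}

For such a map, the real limit is governed by the class $\ell(f)$.

\begin{prop}\label{prop:glue}
Let $f:A\to Y$ be balanced, and write $\ell(f)=\sum_wc_w\ell_w$.
If $g:B\to Y$ is transverse to the cells of $E^+$, then for all large $t$,
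$$
 \chiR(A\times_tB)=\sum_wc_w\,\chiR(g^{-1}\Oo_wE^+)
$$
and
$$
 \sigma(A\times_tB)=\sum_wc_w\,\sigma(g^{-1}\Oo_wE^+).
$$
\end{prop}

\noindent{\bf Proof. }
The second formula follows from~(\ref{eq:product}) and~(\ref{eq:cell}).
For the first, let $c'_w$ be the integers of Lemma~\ref{lem:limit}.
The Bott--Samelson maps of $\Oo_vE^-$ are transverse to the cells of $E^+$.
They are equivariant for $\tau_t$, so their fibre products with $\tau_tf$ and
with $f$ are isomorphic.
Apply Lemma~\ref{lem:limit} to each and take the signed sum, to obtain
$$
 \chiR(f^{-1}\Oo_vE^-)\ =\ \sum_wc'_w\,\chiR(\Oo_wE^+\cap\Oo_vE^-).
$$
We may replace $\chiR$ by $\sigma$ on the left because $f$ is balanced, and on
the right by Lemma~\ref{lem:vector} with $d=n$.
This gives
$\langle\ell(f),\ell_v\rangle=\sum_wc'_w\langle\ell_w,\ell_v\rangle$ for all
$v$.
The pairing is nondegenerate, so $c'_w=c_w$.
\qed

\section{Schubert conditions on a flag manifold}\label{sec:proof}

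\subsection{Imposing one vector at a time}
We will build Schubert conditions from three operations on a map
$f:A\to\F(D)$.
We may {\it push} $f$ to a smaller flag manifold, by composing with the
projection.
We may {\it pull} it to a larger one, by base change.
Finally, for a vector $z\neq0$ and $d\in D\cup\{n\}$, we may {\it cut} it by
$z$, restricting $f$ to the preimage of the smooth variety
$$
 P_d(z)\ :=\ \{V\in\F(D)\mid z\in V_d\}.
$$
The cut is {\it transverse} if $f$ is transverse to $P_d(z)$.

\begin{lem}\label{lem:ops}
Let $f$ be balanced.
\begin{enumerate}
\item[(i)] Every push and every pull of $f$ is balanced.
\item[(ii)] Let $z=e_1+\dots+e_n$.
 For large $t$, the cut of $\tau_tf$ by $z$ is transverse and balanced.
\end{enumerate}
\end{lem}

\noindent{\bf Proof. }
Neither pushing nor pulling enlarges the cone $\N(f)$, so both preserve
transversality to the cells of $E^-$.
Under a projection of flag manifolds, the preimage of a cell is a union of
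cells, and each cell is the product of its image with an affine space.
This proves (i).

For (ii), let $P:=P_d(z)$.
For general $z'$, the variety $P_d(z')$ is transverse to every
$\Oo_wE^+\cap\Oo_vE^-$, by Kleiman's theorem~\cite{Kl}.
The diagonal torus preserves these intersections and carries a general $z'$ to
$z$.
So $P$ has the same property.
In particular $P$ is transverse to the cells of $E^+$, and hence to $\tau_tf$
for large $t$.
Let $f':A'\to\F(D)$ be the cut.

Let $h:S\to\F(D)$ be a Bott--Samelson map of $\Oo_vE^-$.
Then $B:=h^{-1}(P)$ is smooth, and $h|_B$ is transverse to the cells of $E^+$.
By Lemma~\ref{lem:limit}, it is transverse to $\tau_tf$ for large $t$.
Hence $f'$ is transverse to $h$, and their fibre product is $A\times_tB$.
The cell $\Oo_vE^-$ is an open subset of one such $S$, so $f'$ is transverse to
it.
Apply Proposition~\ref{prop:glue} to each $h|_B$ and take the signed sum:
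$$
 \delta\bigl((f')^{-1}\Oo_vE^-\bigr)\ =\
 \sum_wc_w\,\delta\bigl(\Oo_wE^+\cap\Oo_vE^-\cap P\bigr).
$$
This is zero by Lemma~\ref{lem:vector}.
\qed

\subsection{Grassmannian Schubert data}

\begin{prop}\label{prop:grass}
Given separated Grassmannian Schubert data $w_1,\dots,w_r$, there is a matrix
$[Z_1|\cdots|Z_r]$, totally positive in the basis $e_1,\dots,e_n$, with the
following property.
For the flags it defines, $X\subset\F(D)$ is a signed sum of balanced maps, and
$\ell(X)=\prod_j\pi_j^*\ell_{w_j}$.
\end{prop}

\noindent{\bf Proof. }
Consider first one cell in $\Gr(k,n)$, for a flag $F$ spanned by
$z_1,\dots,z_n$.
It is defined by prescribing $d(a):=\dim(V_k+F_a)$ for $a=0,\dots,n$.
These numbers increase from $k$ to $n$ in steps of $0$ or $1$.
On a chain $V_k\subset V_{k+1}\subset\dots\subset V_n$, impose for
$a=1,\dots,n$ the conditions
\begin{equation}\label{eq:chain}
 z_a\in V_{d(a)},\qquad\mbox{and}\qquad
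 z_a\notin V_{d(a)-1}\ \mbox{ if }\ d(a)>d(a-1).
\end{equation}
By induction on $a$, they say exactly that $V_{d(a)}=V_k+F_a$ for all $a$.
So the variety of such chains maps isomorphically onto the cell.
Each condition in~(\ref{eq:chain}) is either a cut by $z_a$ or the difference of
two cuts by $z_a$.

Let $D_j=\{k_j\}$, and let $X_j\subset\F(\{k_1,\dots,k_j\})$ be defined by the
first $j$ conditions.
Here $X_0$ is the point $\F(\emptyset)$.
To obtain $X_j$ from $X_{j-1}$, pull to the manifold of flags with dimensions
$\{k_1,\dots,k_j\}\cup\{k_j,\dots,n-1\}$, impose~(\ref{eq:chain}) for the
columns of $Z_j$, and push.
This works because no earlier $k_i$ exceeds $k_j$.

Thus $X$ is a signed sum of the results of finitely many sequences of
operations.
Each sequence starts with a point and makes one cut by each of the columns
$z_1,\dots,z_{rn}$ of $Z$, in order.
The list of sequences and their signs depend only on the Schubert data.
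The result of each is equivariant for the action of $GL_n$ on the columns.

We choose the columns inductively.
Suppose that $[z_1|\cdots|z_{i-1}]$ is totally positive and that, in every
sequence, the first $i-1$ cuts are transverse and produce a balanced map.
By Lemma~\ref{lem:ops}(i), the map $f$ just before the $i$th cut is balanced.
Replace $z_1,\dots,z_{i-1}$ by their images under $\tau_t$, which replaces each
such $f$ by $\tau_tf$.
Set $z_i:=e_1+\dots+e_n$.
For large $t$, Lemma~\ref{lem:ops}(ii) shows that all the $i$th cuts are
transverse and balanced.
The new matrix is also totally positive for large $t$.
To see this, expand a minor involving $z_i$ along that column.
The highest power of $t$ comes from its bottom entry, and the coefficient is a
positive minor of the old matrix.

This proves the first assertion.
A transverse cut multiplies $\ell(f)$ by $\ell(P_d(z))$, which is independent of
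$z$.
The effect of a push or a pull on $\ell(f)$ depends only on that class.
So $\ell(X)$ is the same for all matrices $Z$ that make every cut transverse.
A general $Z$ does so by Kleiman's theorem, and~(\ref{eq:generic}) gives the
second assertion.
\qed

\subsection{Proof of Theorem~\ref{thm:main}}
By Proposition~\ref{prop:isotopy}, $\chiR(X)$ depends only on the Schubert data.
Denote it by $\chi(w_1,\dots,w_r)$, and write $\sigma(w_1,\dots,w_r)$ for
$\sigma(X^{\rm gen})$.
We show that they agree by induction on the number of $j$ with $|D_j|>1$.

If there is no such $j$, use the flags of Proposition~\ref{prop:grass}.
They form a positive sequence.
Since $\delta$ vanishes on the source of a balanced map, $\chiR(X)=\sigma(X)$.
The formula for $\ell(X)$ shows that $\sigma(X)=\sigma(X^{\rm gen})$.

Now suppose that $|D_j|>1$, and put $Y:=\F(D_j)$.
Choose a positive matrix $Z$ whose flags are general.
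Take the columns of $Z_j$ as the basis $e_1,\dots,e_n$, so that $E^+=F^j$.
Let $W\subset\F(D)$ be the intersection of all the conditions but the $j$th.
It is a signed sum of fibre products of pulled back Bott--Samelson maps.
As the flags are general, these fibre products are smooth, and their projections
to $Y$ are transverse to the cells of $E^+$.

Choose a cell type $u_k$ on $\Gr(k,n)$ for each $k\in D_j$.
In increasing order of $k$, these are separated Grassmannian data $u$ on $Y$.
Let $T$ be the totally positive matrix and $X_u\subset Y$ the intersection given
by Proposition~\ref{prop:grass}.
Write
\begin{equation}\label{eq:span}
 \ell(X_u)\ =\ \prod_{k\in D_j}\ell_{u_k}\ =\ \sum_wc_w(u)\,\ell_w,
\end{equation}
where each factor is pulled back to $Y$.

In $Z$, replace the block $Z_j$ by the columns of $\tau_tT$, read as coordinates
in the basis $e_1,\dots,e_n$.
This multiplies $Z_j$ on the right by a totally positive matrix, so the result
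is positive by the Cauchy--Binet formula.
Also replace $w_j$ by the list $u$.
The new data are separated, and their intersection is
$W\cap\pi_j^{-1}(\tau_tX_u)$.
Apply Proposition~\ref{prop:glue} to each pair of terms in the signed sums for
$X_u$ and $W$, with $t$ large.
We obtain
$$
 \chi(w_1,\dots,u,\dots,w_r)\ =\ \sum_wc_w(u)\,\chi(w_1,\dots,w,\dots,w_r).
$$
The same identity holds for $\sigma$, by~(\ref{eq:generic})
and~(\ref{eq:span}).
The two left sides are equal by induction.
Therefore
$$
 \sum_wc_w(u)\,(\chi-\sigma)(w_1,\dots,w,\dots,w_r)\ =\ 0
 \qquad\mbox{for every }u.
$$
The ring $H^*(Y,\Q)$ is generated by the Chern classes of the bundles $V_k$ for
$k\in D_j$, and the $\ell_{u_k}$ form a basis for the cohomology of $\Gr(k,n)$.
So the classes~(\ref{eq:span}) span $H^*(Y,\Q)$.
It follows that $(\chi-\sigma)(w_1,\dots,w,\dots,w_r)=0$ for every $w$.
\qed

\section{Further remarks}\label{sec:further}

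\subsection{The original conjecture on a Grassmannian}
We prove Theorem~\ref{thm:M}.
Write $b$ for the sum of the $\Z/2$-Betti numbers.
Smith's inequality says that $b(X(\R))\leq b(X(\C))$.

Identify $\C^{m+p}$ with the polynomials of degree less than $m+p$.
The osculating flag at $s\in\PP^1$ is the filtration by order of vanishing.
The Wronskian of a $p$-plane $V$ is a non-zero binary form of degree $mp$, linear
in the Pl\"ucker coordinates.
Its order of vanishing at $s$ is the codimension of the cell at $s$ which
contains $V$~\cite{EH}.
In particular, the Wronski map is finite.
\medskip

\noindent{\bf The $M$-property fails on $\Gr(2,5)$. }
Choose five real points which are permuted cyclically by a rotation of
$\PP^1(\R)$ of order five.
Let $C$ be the set of $V$ whose Wronskian vanishes at all five.
This is a curve, and as a linear section of $\Gr(2,5)$ it is connected and has
at most five irreducible components.
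So $\chi(C(\C))\leq6$.

The rotation has distinct eigenvalues on $\C^5$.
A $2$-plane fixed by it is therefore spanned by eigenvectors, and its Wronskian
vanishes only at the two non-real fixed points in $\PP^1$.
Thus the rotation acts freely on $C$, and $5$ divides $\chi(C(\C))$.

At each of the five points, a point of $C$ lies in a cell of codimension at most
two, along which the Schubert hypersurface is smooth.
By Proposition~\ref{prop:isotopy}, $C(\R)$ is a disjoint union of circles.
So $\chi(C(\C))$ is also even, and we conclude that $\chi(C(\C))\leq0$.

Let $X$ be the intersection of the cells of codimension one at the five points
and the open cells at finitely many other real points.
We take $\infty$ to be among the latter.
Then $X$ is $C$ with some number $q$ of points removed.
The sixth root of the Wronskian of a real point of $C$ is real.
So we may choose the other points so that each circle of $C(\R)$ loses a point.
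Then
$$
 b(X(\R))\ \leq\ q,\qquad b(X(\C))\ \geq\ 2-\chi(X(\C))\ \geq\ q+2.
$$

\noindent{\bf It fails on all larger Grassmannians. }
By duality~\cite[Lemma 3.7(i)]{So}, we may assume $p\geq2$ and $m\geq3$.
Take the cell at $\infty$ where $V$ has a basis of degrees
$0,1,\dots,p-3,p+1,p+2$.
Differentiating $p-2$ times identifies it with the open cell at $\infty$ of
$\Gr(2,5)$, and preserves Wronskians up to a scalar.
So the same curve $X$ occurs as an intersection of cells.
\medskip

\noindent{\bf It holds in the remaining cases. }
Each cell is a linear section of the Grassmannian with a hyperplane removed.
Suppose that $\min(m,p)=1$, or that $m=p=2$ and some cell has codimension at
least two.
Then the closure of some cell is a linear space, and $X$ is empty or the
complement of a real hyperplane arrangement.
Its number of real regions equals $b(X(\C))$, by the theorems of Zaslavsky and
Orlik--Solomon~\cite{OT}.

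It remains to treat $\Gr(2,4)$ with cells of codimension at most one.
Suppose first that one of them, at $\infty$, has codimension one.
This cell is the space $\A^3$ of planes
$\langle x+\alpha,\ x^3+\beta x^2+\gamma\rangle$, with Wronskian
$$
 f(x)=2x^3+(3\alpha+\beta)x^2+2\alpha\beta x-\gamma,\qquad
 f'(x)=2(x+\alpha)(3x+\beta).
$$
If $f$ has only real roots, then so does $f'$, and $\alpha,\beta,\gamma$ are
real.

Call a smooth variety {\it tight} if its real components are $\Z/2$-acyclic and
their number is the total Betti number of its complex points.
The complement of a tight closed hypersurface in a tight variety is tight.
Indeed, the exact sequence of compactly supported cohomology shows that the real
components remain acyclic and that their numbers add.
It also shows that the complex Betti sums at most add, and Smith's inequality
forces equality.

Each surface $f(s)=0$ is a plane $\A^2$.
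Within it, $f'(s)=0$ defines two lines, and $f(s')=0$ defines the hyperbola
$$
 (2\alpha+s+s')(2\beta+3s+3s')\ =\ -(s-s')^2.
$$
These curves meet one another only where $f$ has three real roots, hence only in
real points.
A line or a hyperbola with finitely many real points removed is tight.
By induction, so is one of the planes with finitely many of these curves
removed, and then so is $\A^3$ with finitely many of the surfaces removed.
Apart from finite sets of real points, these varieties include all the
intersections in question.

Finally, let $X$ be the intersection of $r$ open cells, that is, the complement
of $r$ Schubert hypersurfaces.
One, two, three, and four of these hypersurfaces meet in a quadric cone,
$\PP^1\times\PP^1$, a smooth conic, and two real points.
Five have no common point.
Let $b_i(j)$ be the total compactly supported Betti number of the complex points
lying on $i$ given hypersurfaces and off $j$ others.
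Then $b_i(j+1)\leq b_i(j)+b_{i+1}(j)$, and $b_3(j)=2j$ for $j\geq1$.
For $j=1$ and $i=2,1,0$, the varieties are a smooth affine quadric surface, the
singular $2\times2$-matrices, and $\A^4$.
So $b_2(1)=2$, $b_1(1)=3$, and $b_0(1)=1$.
Summing the inequalities gives $b_2(j)\leq 2+2\binom j2$, then
$b_1(j)\leq 2j+1+2\binom j3$, and then
$$
 b(X(\C))\ =\ b_0(r)\ \leq\ r^2+2\binom r4.
$$

On the real side, the $r$ points cut $\PP^1(\R)$ into $r$ arcs.
The set of arcs containing an odd number of roots of the Wronskian is locally
constant on $X(\R)$.
Every quartic with distinct real roots is the Wronskian of exactly two planes,
both real~\cite[Example 2.2]{So}.
So every set of zero, two, or four arcs occurs.
For four arcs, the possible Wronskians form a product of intervals, and its
double cover has two components.
Thus $X(\R)$ has at least $1+\binom r2+2\binom r4$ components.
It is a $4$-manifold, and inclusion and exclusion gives
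$\chi(X(\R))=2-r+2\binom r4$.
Hence
$$
 b(X(\R))\ \geq\ 2\left(1+\binom r2+2\binom r4\right)-\chi(X(\R))
 \ =\ r^2+2\binom r4.
$$
With Smith's inequality, this completes the proof of Theorem~\ref{thm:M}.
\qed

\subsection{Further questions}
Theorem~\ref{thm:main} determines the Euler characteristic of $X(\R)$.
It does not determine the individual Betti numbers, and we have not settled the
following questions.
\medskip

\noindent{\bf Question 1: }
Is there a combinatorial model for $X(\R)$ in every dimension, extending the
description of real Schubert curves by tableaux in~\cite{Le}?
\medskip

By the Lefschetz formula, $\chiR(X)$ is the alternating sum of the traces of
complex conjugation on the groups $H^i_c(X(\C))$.
\medskip

\noindent{\bf Question 2: }
For general positive flags, does Theorem~\ref{thm:main} hold one degree at a
time?
That is, is the trace of conjugation on $H^i_c(X(\C))$ equal to
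$\sum_{a,b}(-1)^ah^{a,b}(H^i_c(X(\C)))$?
\medskip

\noindent{\bf Question 3: }
For Schubert data on a flag manifold that are not separated, is there some
choice of general real flags with $\chiR(X)=\sigma(X)$?
In dimension zero this is Question 1 of~\cite{So}.

\end{document}
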